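\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\oK}{\overline K}
\newcommand{\og}{\overline g}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dt}{dt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Tate's genus change theorem in arbitrary dimension]
{Fibrations by non-smooth varieties and\\
Tate's genus change theorem in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14D06, 14G17, 14B05, 14F20}

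\keywords{Bertini--Sard theorem, moving singularities, genus change,
vanishing cycles, wild inertia, Milnor number}


\begin{abstract}
We extend Tate's genus change theorem from curves to varieties of any
dimension: at a regular fibre of a proper flat family in characteristic $p$,
every Betti number drops by a multiple of $p-1$. The cause is that the
vanishing cycles are totally wild, and for odd $p$ this property characterizes
the isolated moving singularities. We deduce a sharp Bertini--Sard theorem for
projective fibrations of arbitrary fibre dimension.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent
In characteristic zero the general fibres of a dominant morphism
$\phi:T\to B$ of smooth varieties are smooth. Zariski~\cite{Z} found that this
statement, the Bertini--Sard theorem, is false in characteristic $p$. For odd
$p$ the simplest example is the pencil $y^2=z^p-t$, each of whose members has a
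singular point that moves with $t$. Since the work of Bombieri and
Mumford~\cite{BM}, fibrations of this kind have been part of the classification
of algebraic varieties.

The generic fibre of $\phi$ is a regular scheme over the imperfect field
$k(B)$, so the problem is to measure how far a regular variety can be from being
smooth. For curves the basic answer is due to Tate~\cite{T}. If $g$ is the
arithmetic and $\og$ the geometric genus, then $2g-2\og$ is a multiple of $p-1$.
Hence singularities can move only when $p\le 2g+1$. The classification of the
exceptions starts from this theorem. The extremal case $p=2g+1$ was treated by
Stichtenoth~\cite{Sti}, and genus two in characteristic two by Simarra Ca\~nate
and St\"ohr~\cite{SS}, whose paper is our point of departure. For recent work on
curves see \cite{HS} and \cite{IIL}.

Extensions to higher dimension, which were anticipated in \cite{Sc2}, have been
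obtained by Patakfalvi and Waldron~\cite{PW}, Tanaka~\cite{Ta}, and Nagamachi
and Takamatsu~\cite{NT}. They describe how the canonical divisor changes, and so
they concern singularities in codimension at most one. For isolated
singularities Schr\"oer~\cite{Sc1} found several necessary conditions, among
them that the Tjurina number is divisible by $p$. The rational double points
that move were studied by Hirokado~\cite{Hi} and in \cite{Sc1}. For surfaces
with ample or nef anticanonical divisor, bounds on $p$ are given in \cite{BT}
and \cite{WZ}.

\medskip
In this paper we read $2g$ and $2\og$ as Betti numbers, and we prove Tate's
theorem in this form in every dimension. If a regular variety is the special
fibre of a proper flat family over a discrete valuation ring, then its
cohomology is the part of the cohomology of the generic fibre that is fixed by
the wild inertia group (Theorem~\ref{B1}). It follows that \textit{each Betti
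number drops by a multiple of $p-1$} (Theorem~\ref{B3}). No condition is imposed
on the non-smooth locus, and the variety may even be geometrically non-reduced.

Our main result, Theorem~\ref{D1}, says that this is the exact obstruction.
\textit{In odd characteristic, an isolated non-smooth point of a local complete
intersection is regular, that is, it is a moving singularity, if and only if in
every smoothing the wild inertia group fixes no non-zero vanishing cycle.} The
number of vanishing cycles of a moving singularity is a positive multiple of
$p-1$. For odd $p$ it equals $p-1$ only for the singularity
$z^p+y_1^2+\dots+y_n^2=0$ of Zariski's type (Theorem~\ref{D2}).

In the last section we obtain the analogue of the bound $p\le 2g+1$ for all
regular projective varieties, smoothable or not (Theorem~\ref{E1}). For
intersections of two quadrics it gives the exact set of exceptional primes in
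every dimension (Theorem~\ref{E3}). It also gives a topological criterion for a
smooth projective variety to be reflexive (Corollary~\ref{E4}).

Several ingredients are known. The computation behind Theorem~\ref{B1} is
Grothendieck's computation of tame nearby cycles \cite[Exp.~I]{SGA7}, which rests
on the purity theorem of Gabber~\cite{Fu1}. Our observation is that it needs the
fibre to be regular, not smooth. Wild monodromy over perfect residue fields is
studied by this method in \cite{Ni}, and reduction of curves over imperfect ones
in \cite{Lo}. The group theory is the one that makes abelian varieties of
dimension $g$ tamely ramified for $p>2g+1$ (see \cite{ST}). A complex relative of
Theorem~\ref{D1} is A'Campo's theorem~\cite{AC} that monodromy detects smoothness.

In characteristic two Theorem~\ref{B1} remains valid, but the congruences are
empty, as Tate's is, and the converse part of Theorem~\ref{D1} is false. We do
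not attempt a list of the moving singularities of larger Milnor number.

\section{Generic fibres and vanishing cycles}
\label{A}
\noindent
In this section we fix the notation and collect the facts that we take from
\'etale cohomology.

Let $\phi:T\to B$ be a dominant projective morphism of smooth irreducible
varieties over an algebraically closed field of characteristic $p$. Its generic
fibre $X$ is regular, and almost all fibres are smooth if and only if $X$ is
smooth over $k(B)$. The non-smooth points of $X$ are the \textit{moving
singularities} of $\phi$. Conversely, every regular scheme of finite type over a
field $K$ of characteristic $p$ is a base extension of the generic fibre of a
morphism of smooth varieties (see \cite[Section~1]{Sc1}). We therefore work with
regular schemes over an arbitrary such field $K$. They are local complete
intersections, and they stay regular under separable extensions of $K$.

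\textit{We fix a prime $\ell\ne p$ that is a primitive root modulo $p$.} For a
proper scheme $V$ over a field, $H^i(V)$ is the cohomology with coefficients in
$\Ql$ of its extension to the algebraic closure. We denote the Betti numbers by
$b_i(V)$ and the Euler characteristic by $e(V)$. If $V$ is a projective local
complete intersection of pure dimension $n$, then $c_n(V)$ is the degree of the
top Chern class of its virtual tangent bundle. It is equal to $e(V)$ when $V$ is
smooth.

Let $X\subset\PP^N_K$ be of pure dimension $n$. For $0\le m\le n$ we write $X_m$
for the intersection of $X$ with $n-m$ hyperplanes whose coefficients are
indeterminates over $K$.

\begin{prop}
\label{A1}
If $X$ is regular, then $X_m$ is regular and
\[
b_i(X_m)=b_{2m-i}(X_m)=b_i(X)\quad\text{for each}\;\; i<m.
\]
If the non-smooth locus of $X$ has codimension $m$, then the non-smooth locus of
$X_m$ is finite and non-empty.
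\end{prop}
\begin{proof}
The pairs formed by a point of $X$ and a linear form vanishing at it make up a
vector bundle over $X$, and $X_{n-1}$ is a localization of this bundle. So
$X_{n-1}$ is regular. By Bertini's theorem on hyperplane sections it is smooth
where $X$ is smooth. Being a Cartier divisor, it is smooth nowhere else. The
assertions on regularity and smoothness follow by induction.

By absolute purity \cite{Fu1}, applied to the regular pair $X\subset\PP^N_K$, the
dualizing complex of $X$ is $\Ql(n)[2n]$. This persists over $\oK$, and so
$H^*(X)$ satisfies Poincar\'e duality. Together with Artin's vanishing theorem
for affine schemes, duality gives the weak Lefschetz theorem. The same holds for
each $X_m$.
\end{proof}

The proof also shows that $H^*(X)$ is intersection cohomology. Hence the Betti
numbers of a regular projective variety do not depend on our choice of $\ell$
(see \cite{Fu2}).

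Now let $K$ be separably closed. Let $\O$ be a henselian discrete valuation ring
with residue field $K$, prime element $\pi$ and fraction field $E$. The
characteristic of $E$ may be zero. Let $E^t\subset E^{sep}$ be the field
generated by the roots $\pi^{1/m}$ with $p\nmid m$. The \textit{wild inertia
group}
\[
P:=\Gal(E^{sep}|E^t)
\]
is a pro-$p$ group, whether $K$ is perfect or not. A pro-$p$ group acts on a
finitely generated $\Z_\ell$-module through a finite quotient, and taking its
invariants is exact.

A \textit{deformation} of a $K$-scheme $X$ is a flat $\O$-scheme $\X$ of finite
type with special fibre $X$. It is a \textit{smoothing} if $\X_E$ is smooth. We
write $\Phi^i$ for its sheaves of vanishing cycles \cite[Exp.~XIII]{SGA7}. They
are supported in the non-smooth locus of $X$.

Suppose that $X$ is a local complete intersection of pure dimension $n$ with
isolated non-smooth points. Then $\Phi^i=0$ for $i\ne n$, because up to a shift
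the constant sheaf on $\X$ and its complex of vanishing cycles are perverse (see
\cite[Section~4]{I1}, \cite[Section~2]{I2}). In this case we write $\Phi_x$ for
the stalk of $\Phi^n$ at $x$. If moreover $\X$ is proper, then we have the
identity of virtual Galois modules
\begin{equation}
\label{van}
\sum_i(-1)^i[H^i(\X_E)]=\sum_i(-1)^i[H^i(X)]+(-1)^n\Big[\bigoplus_x\Phi_x\Big],
\end{equation}
where the action on $H^i(X)$ is trivial. The identity also holds when the residue
field is not separably closed. Then the Galois group acts on $H^i(X)$ through the
residue field, and it permutes the geometric non-smooth points $x$. At an
ordinary quadratic point $\Phi_x$ has dimension one \cite[Exp.~XV]{SGA7}.

\section{The drop of the Betti numbers at a regular fibre}
\label{B}
\noindent
In this section the non-smooth locus is arbitrary.

\begin{thm}
\label{B1}
Let $\X$ be a deformation of $X$. If $X$ is regular at the geometric point $x$,
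then
\[
(\Phi^i_x)^P=0\quad\text{for each}\;\; i.
\]
If $\X$ is proper and $X$ is regular, then specialization gives isomorphisms
\[
H^i(X)\;\xrightarrow{\ \sim\ }\;H^i(\X_E)^P .
\]
\end{thm}
\begin{proof}
It is enough to treat the coefficients $\Lambda=\Z/\ell^r$. Let $A$ be the strict
henselization of $\X$ at $x$. Then $\Phi^i_x$ is the reduced cohomology in degree
$i$ of $\Spec(A\otimes_\O E^{sep})$. As $P$ is a pro-$p$ group, the
Hochschild--Serre spectral sequence gives
\[
H^i(A\otimes_\O E^{sep},\Lambda)^P=H^i(A\otimes_\O E^t,\Lambda)
=\varinjlim_{p\nmid m}H^i(A_m[1/\pi_m],\Lambda),
\]
where $A_m=A[\pi_m]/(\pi_m^m-\pi)$. The ring $A_m$ is strictly henselian and
$\pi_m$ is not a zero divisor in it. The quotient $A_m/\pi_m=A/\pi$ is regular by
hypothesis. Hence $A_m$ is regular, and $\pi_m$ defines a regular divisor.

By absolute purity \cite{Fu1} the cohomology of $A_m[1/\pi_m]$ is $\Lambda$ in
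degree zero, is generated by the Kummer class of $\pi_m$ in degree one, and
vanishes in higher degrees. The Kummer class becomes zero when $m$ is replaced by
$m\ell^r$. Thus only the constants survive in the limit, which proves the first
assertion.

Since taking $P$-invariants is exact, the hypercohomology of $X$ with values in
the complex of vanishing cycles has no invariants either. The second assertion
now follows from the long exact sequence of vanishing cycles.
\end{proof}

\begin{lem}
\label{B2}
If a finite $p$-group acts on a finite-dimensional $\Ql$-vector space $V$ without
non-zero invariants, then $\dim V$ is a multiple of $p-1$.
\end{lem}
\begin{proof}
We may assume that $V$ is irreducible and that the group acts faithfully. The
group is non-trivial, so it has a central element $\sigma$ of order $p$. The
fixed space of $\sigma$ is a proper subrepresentation, and hence it is zero. Thus
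$V$ is a module over $\Ql[\sigma]/(1+\sigma+\dots+\sigma^{p-1})$. By the choice
of $\ell$ this ring is a field of degree $p-1$.
\end{proof}

\begin{thm}
\label{B3}
Let $\X\to S$ be a proper flat morphism onto a regular integral noetherian
scheme with generic point $\eta$. Let $s\in S$ be a point of characteristic $p$
whose fibre $\X_s$ is regular. Then for each $i$ the difference
\[
b_i(\X_\eta)-b_i(\X_s)
\]
is a non-negative multiple of $p-1$.
\end{thm}
\begin{proof}
We may assume that $s\ne\eta$. The order function of the regular local ring
$\O_{S,s}$ is a discrete valuation, whose residue field is purely transcendental
over $\kappa(s)$. Let $\O$ be the strict henselization of its valuation ring. The
residue field of $\O$ is separable over $\kappa(s)$, and so $\X\times_S\Spec\O$
has a regular special fibre. Now we apply Theorem~\ref{B1} and Lemma~\ref{B2}.
\end{proof}

A regular geometrically integral projective curve is smoothable, and over $\oK$
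its singularities are unibranch. So its first Betti number is $2\og$, while that
of a smoothing is $2g$, and we recover Tate's theorem. In the same way, the Betti
numbers of any regular complete intersection in $\PP^N_K$ are congruent modulo
$p-1$ to those of a smooth one of the same multidegree.

\section{Milnor numbers in positive characteristic}
\label{C}
\noindent
A regular variety need not have a global smoothing. To treat all of them we need
a substitute for Rosenlicht's genus drop formula. Over the complex numbers it is
provided by the Milnor numbers (see \cite{SeS}). Their usual algebraic definition
is unsuitable in characteristic $p$, so we derive here what we need.

By a \textit{germ} of dimension $n\ge1$ over a separably closed field we mean the
henselization at a closed point $x$ of a scheme $V$ that is defined near $x$ by
$c=N-n$ polynomials $f_1,\dots,f_c$ in $\A^N$, and is smooth of dimension $n$ in
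a punctured neighbourhood of $x$.

Germs are finitely determined. Indeed, the maximal minors of the Jacobian matrix
generate an ideal that contains a power of $\m_x$. So by Tougeron's implicit
function theorem \cite[Section~5]{Ar} the isomorphism class of the germ is
unchanged if the $f_j$ are modified by elements of $\m_x^r$ with $r$ large. The
same holds for a germ together with a function $h$ that is smooth in a punctured
neighbourhood of $x$. To see this, we make $h$ one of the coordinates and apply
the theorem to the remaining ones.

For large $d$ the forms of degree $d$ that lie in $\m_x^r$ separate tangent
vectors at all other points of $\PP^N$. Hence general forms $F_1,\dots,F_c$ of
degree $d$ with $F_j\equiv f_j \bmod\m_x^r$ define a complete intersection
$Y\subset\PP^N$ that has the given germ at $x$ and is smooth elsewhere. We call
$Y$ a \textit{projective model} of the germ. If $G_1,\dots,G_c$ define a smooth
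complete intersection of the same degrees, then the forms $F_j+sG_j$ define a
smoothing of $Y$.

In the rest of this section the ground field $k$ is algebraically closed.

\begin{prop}
\label{C1}
One can attach to each germ an integer $\mu(x)$, which depends only on its
isomorphism class, such that
\begin{equation}
\label{mil}
(-1)^n\big(c_n(V)-e(V)\big)=\sum_{x}\mu(x)
\end{equation}
for every projective local complete intersection $V$ of pure dimension $n$ with
finitely many singular points $x$.
\end{prop}
\begin{proof}
Let $h$ be a function on the germ that is smooth away from $x$, for instance a
general linear function. Let $\ind_x(h)$ be the colength in $\O_{V,x}$ of the
ideal of maximal minors of the Jacobian matrix of $(f_1,\dots,f_c,h)$. Let
$\dt_x(h)$ be the dimension plus the Swan conductor of the space of vanishing
cycles of $h$ at $x$, which lies in degree $n-1$. We put
\begin{equation}
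\label{def}
\mu(x):=\ind_x(h)-\dt_x(h).
\end{equation}
By finite determinacy this number depends only on a finite jet of $h$. If $V$ is
smooth at $x$, then it is zero by Deligne's Milnor formula
\cite[Exp.~XVI, 2.4]{SGA7}.

Let $V$ be projective, and choose such a function at each singular point. Take a
pencil of forms of large degree that has the chosen jets at these points and is
otherwise general. By a dimension count, its base locus $C$ on $V$ is smooth of
codimension two and avoids the singular points. Moreover, on its total space
$V'\subset V\times\PP^1$ the projection $h:V'\to\PP^1$ has only finitely many
critical points $z$. We have $e(V')=e(V)+e(C)$, and the adjunction formula gives
$c_n(V')=c_n(V)+e(C)$.

Let $H$ be a general fibre of $h$. The Grothendieck--Ogg--Shafarevich formula
together with \eqref{van} gives
\[
e(V')=2\,e(H)+(-1)^n\sum_z\dt_z(h).
\]
Let $\mathcal N$ be the normal bundle of $V'$ in $W=\PP^N\times\PP^1$. The map
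$\mathcal N^\vee\oplus h^*\Omega_{\PP^1}\to\Omega_W|_{V'}$ drops rank exactly at
the points $z$, that is, in the expected codimension. As $V'$ is
Cohen--Macaulay, Porteous' formula \cite[Theorem~14.4]{F} says that the length of
the degeneracy scheme is the degree of
$c_n(\Omega_W|_{V'}-\mathcal N^\vee-h^*\Omega_{\PP^1})$. This means that
\[
c_n(V')=2\,e(H)+(-1)^n\sum_z\ind_z(h).
\]
By subtracting we obtain \eqref{mil}.

The left side of \eqref{mil} does not depend on the chosen functions. Applying
the formula to a projective model, we conclude that \eqref{def} does not depend
on $h$.
\end{proof}

We call $\mu(x)$ the \textit{Milnor number}. By Artin approximation \cite{Ar} it
depends only on the completed local ring. For a smoothing of a projective model,
\eqref{van} and \eqref{mil} give
\begin{equation}
\label{dim}
\mu(x)=\dim\Phi_x\ge0 .
\end{equation}
In dimension zero, \eqref{mil} holds if we define $\mu(x)$ as the length of the
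local ring minus one.

\begin{prop}
\label{C2}
{\rm(a)} Let $f_j(s,z)\in k[s,z_1,\dots,z_N]$ be polynomials that vanish for
$z=0$ and define a germ $x$ for $s=0$. Let $x'$ be the germ that they define at
the origin over the algebraic closure of $k(s)$. Then $\mu(x)\ge\mu(x')$.

{\rm(b)} The Milnor number of a singular germ is positive.
\end{prop}
\begin{proof}
(a) Choose a projective model $Y$ of $x$, with $r$ so large that it also
determines $x'$. Add to $F_j$ the homogenization of $f_j(s,z)-f_j(0,z)$. We get a
deformation of $Y$ whose generic fibre has finitely many singular points, one of
its germs being $x'$. The number $c_n$ is the same on both fibres. By \eqref{van}
and \eqref{mil}, $\mu(x)$ is the sum of $\dim\Phi_x$ and the Milnor numbers of
the generic fibre. All these terms are non-negative.

(b) We may assume that all $f_j$ lie in $\m_x^2$. By adding $sz_j$ to $f_j$ for
$j\ge2$ and applying (a), we reduce to a singular hypersurface. Let $F=0$ be a
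projective model, and let $G=0$ be a smooth hypersurface of the same degree that
misses $x$. The total space $F+sG=0$ is smooth at $x$, and there the function $s$
has an isolated critical point. Deligne's formula gives
$\dt_x(s)=\ind_x(s)>0$, and so $\Phi_x\ne0$.
\end{proof}

If $p$ is odd, then the singularity $A_a$ with equation
$z^{a+1}+y_1^2+\dots+y_n^2=0$ has Milnor number $a$, even when $p$ divides $a+1$.
Indeed, $\ind(z)=a+1$. The fibre $z=0$ has an ordinary quadratic point, on whose
vanishing cycle the inertia group acts by signs \cite[Exp.~XV]{SGA7}, and so
$\dt(z)=1$.

\section{A characterization of the isolated moving singularities}
\label{D}
\noindent
Let $K$ be separably closed, and let $x$ be an isolated non-smooth point of a
local complete intersection $X$ of dimension $n\ge1$ over $K$. Exactly one point
of $X\otimes_K\oK$ lies over $x$, and we denote its Milnor number by $\mu(x)$. A
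\textit{smoothing of $x$} is a smoothing of any $K$-scheme that has the same germ
at $x$.

\begin{thm}
\label{D1}
{\rm(a)} If $X$ is regular at $x$, then $\Phi_x^P=0$ for every smoothing of $x$,
and $\mu(x)$ is a positive multiple of $p-1$.

{\rm(b)} Conversely, if $p$ is odd and $\Phi_x^P=0$ for every smoothing of $x$
over $K[[s]]$, then $X$ is regular at $x$.
\end{thm}
\begin{proof}
The first assertion of (a) is part of Theorem~\ref{B1}. We apply it to a
smoothing of a projective model defined over $K$. The second assertion then
follows from \eqref{dim}, Lemma~\ref{B2} and Proposition~\ref{C2}(b).

To prove (b), we assume that $X$ is not regular at $x$ and construct a smoothing
with $\Phi_x^P\ne0$. Let $\m\subset K[z_1,\dots,z_N]$ be the maximal ideal of
$x$. The equations $f_j$ are linearly dependent in $\m/\m^2$, so we can choose
them such that $f_1\in\m^2$. Then a projective model $Y$ has $F_1\in\m^2$. We
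proceed in three steps.

\smallskip
(i) \textit{A deformation with ordinary quadratic points.}
The extension $\kappa(x)|K$ is purely inseparable. Hence $\m$ is generated by
polynomials
\[
u_i=z_i^{q_i}-v_i(z_1,\dots,z_{i-1})\qquad(i=1,\dots,N),
\]
where the $q_i$ are powers of $p$. We replace $u_i$ by $u_i+sz_i$ whenever
$q_i>1$. The new polynomials define a closed subscheme $Z$ of $\PP^N_{K[[s]]}$
that is finite and flat over $K[[s]]$. Its special fibre is $x$ and its generic
fibre is \'etale.

Let $\I$ be the ideal sheaf of $Z$. It is locally generated by a regular
sequence, so the quotients by its powers are flat over $K[[s]]$. Therefore, if
the degree $d$ of the model is large, we can lift $F_1$ to a section $F_1'$ of
$\I^2(d)$, and $F_2,\dots,F_c$ to sections $F_2',\dots,F_c'$ of $\I(d)$. We can
also assume that the forms of degree $d$ induce all jets of order two at the
geometric points of the generic fibre of $Z$.

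The possible lifts form a coset of a lattice in the $K((s))$-vector space of all
such sections, so they are Zariski dense in it. Hence we can arrange that at
these points $dF_2',\dots,dF_c'$ are independent, and that the quadratic part of
$F_1'$ is non-degenerate on their common kernel. We obtain a deformation of $Y$.
Its generic fibre $Y'$ has finitely many non-smooth points, and those that lie on
$Z$ are ordinary quadratic points. Let $\Phi'$ be the space of vanishing cycles
of this deformation at $x$.

\smallskip
(ii) \textit{A smoothing over a field with a valuation of rank two.}
Let $G_1,\dots,G_c$ be forms of degree $d$ over $K$ that define a smooth complete
intersection. The forms $F_j'+tG_j$ define a flat family over $A=K[[s,t]]$, which
is smooth over $A[1/g]$ for some $g\ne0$. Let $M$ be the middle cohomology of its
generic fibre.

Let $\Gamma$ be the absolute Galois group of $\Omega=K((s))((t))$. This field is
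henselian for a valuation of rank two with separably closed residue field $K$.
So the Sylow $p$-subgroup $Q$ of $\Gamma$ is normal. Over $K((s))[[t]]$ the
family is a smoothing of $Y'$. Let $\Phi''$ be the direct sum of its spaces of
vanishing cycles.

We apply \eqref{van} to both deformations. The group $Q$ acts trivially on the
cohomology of $Y$, and on the cohomology of the generic fibre outside the middle
degree. Hence, by \eqref{mil}, we get $\dim\Phi'+\dim\Phi''=\mu(x)$ and
\[
\dim M/M^Q=\mu(x)-\dim(\Phi')^Q-\dim(\Phi'')^Q .
\]
The ordinary quadratic points contribute to $\Phi''$ a direct sum of lines, which
are permuted by $Q$. Since $p$ is odd and $\ell$ is a primitive root, $\Ql$
contains no primitive $p$-th root of unity. So the stabilizer of such a line in
$Q$ acts trivially on it, and by summing over an orbit we get a non-zero
invariant vector. Therefore
\begin{equation}
\label{less}
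\dim M/M^Q<\mu(x).
\end{equation}

\smallskip
(iii) \textit{Return to one parameter.}
Let $\overline M$ be the reduction modulo $\ell$ of a lattice of $M$ that is
stable under the fundamental group of $\Spec A[1/g]$. Let $\Pi$ be the finite
group by which this fundamental group acts on $\overline M$, and let
$D\subseteq\Pi$ be the image of $\Gamma$. The image of $Q$ is the only Sylow
$p$-subgroup of $D$.

Consider the increasing sequence of complete local rings
\[
A_\nu=K[[s,\,t/s^\nu]]\subset\Omega .
\]
Each non-zero element of $A_\nu$ becomes a monomial times a unit in a later
member of the sequence. Hence their union is a henselian valuation ring, whose
fraction field $\Omega_0$ is the union of the rings $A_\nu[1/st]$. The field
$\Omega_0$ is then also henselian for the coarser $t$-adic valuation, and
$\Omega$ is its completion. So $\Omega_0$ also has the absolute Galois group
$\Gamma$.

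It follows that the $\Pi$-torsor over $A[1/g]$ defined by $\overline M$ reduces
to the subgroup $D$ over $\Omega_0$. Thus for some $\nu$ the element $g$ is
invertible in $A_\nu[1/st]$ and the torsor reduces to $D$ over this ring. The
substitution $t=s^{\nu+1}$ maps $A_\nu[1/st]$ to $K((s))$. Therefore it defines a
smoothing of $Y$ over $K[[s]]$, whose monodromy on $\overline M$ lies in $D$ up
to conjugation.

The image of the wild inertia group $P$ of this smoothing is a $p$-group, and so
it lies in the image of $Q$. For a pro-$p$ group the invariants in $M$ and in
$\overline M$ have the same dimension. By \eqref{van} and \eqref{less} we
conclude that
\[
\mu(x)-\dim\Phi_x^P=\dim M/M^P\le\dim M/M^Q<\mu(x),
\]
that is, $\Phi_x^P\ne0$.
\end{proof}

\noindent
\textbf{Remark.}
Part (b) fails for $p=2$. Let $a\in K\setminus K^2$, and let $x$ be the origin of
the cubic $y^2=z^3+az^2$, which is not a regular point. The Weierstrass equations
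form a versal family for this singularity, so by \cite{El} every smoothing of $x$
is locally a Weierstrass cubic. Then $\Phi_x$ is the first cohomology of an
elliptic curve, on which $P$ acts with determinant one. If $\Phi_x^P\ne0$, then
$P$ acts trivially, and the curve becomes semistable over a tame extension, whose
residue field is still $K$. Over this extension the equation is not minimal, and
so its reduction is $K$-isomorphic to $y^2=z^3$. This is impossible, because the
tangent cone $y^2=az^2$ is reduced over $K$.

\medskip
We now determine the smallest moving singularities.

\begin{thm}
\label{D2}
Let $p$ be odd and let $X$ be regular at $x$. Then $\mu(x)=p-1$ if and only if
the singularity of $X\otimes_K\oK$ over $x$ is formally isomorphic to
\[
z^p+y_1^2+\dots+y_n^2=0.
\]
\end{thm}
\begin{proof}
Since $A_a$ has Milnor number $a$, it suffices to prove that $\mu(x)\ge p$ when
the singularity is not of type $A$.

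Near $x$ we embed $X$ into a smooth $K$-scheme $W$ of the least possible
dimension $n+c$. Then the differentials of the equations $f_1,\dots,f_c$ vanish
at $x$. A regular rational point is smooth, so $\kappa(x)\ne K$, and hence
$\kappa(x)$ has a non-zero $K$-derivation $\partial$. The truncated exponential
$\sum_{i<p}z^i\partial^i/i!$ defines a surjective homomorphism
\[
\kappa(x)\otimes_K\oK\longrightarrow\oK[z]/(z^p).
\]
We choose formal coordinates $z,y_1,\dots,y_{n+c-1}$ on $W\otimes_K\oK$ in which
the corresponding subscheme has the ideal $(z^p,y)$. The $f_j$ and their partial
derivatives lie in this ideal, and therefore
\[
f_1,\dots,f_c\in\fa:=(z^p)+(y)^2 .
\]
In particular, the quadratic part $q$ of $f_1$ involves only the $y_i$. If $c=1$
and $q$ is non-degenerate, then the singularity is of type $A$. In the other
cases we deform it to $A_p$, so that $\mu(x)\ge p$ by Proposition~\ref{C2}(a). At
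each stage finite determinacy allows us to replace power series by polynomials.

Let $c\ge2$. After a linear change of the $y_i$ we can assume that the $y_1$-axis
is isotropic for $q$ and orthogonal to the axes of $y_2,\dots,y_n$. We add
$sy_{n+j-1}$ to $f_j$ for $j\ge2$ and eliminate these $c-1$ variables. The result
is a hypersurface whose equation lies in $\fa$, and whose quadratic part does not
involve $y_1$. If $c=1$ and $q$ is degenerate, we are in this situation from the
start.

Now we add $s(z^p+zy_1^2+y_2^2+\dots+y_n^2)$ and split off the squares of
$y_2,\dots,y_n$. There remains a series in the ideal $(z^p,y_1^2)$, in which
$y_1^2$ does not occur, while $z^p$ and $zy_1^2$ do. This is the singularity
$D_{p+1}$, with normal form $z(y_1^2-z^{2k})$ where $k=(p-1)/2$ (see \cite{GK}).
By adding $s(y_1-z^k)^2$ we get
\[
(y_1-z^k)\big(z(y_1+z^k)+s(y_1-z^k)\big).
\]
The two factors define smooth branches that meet with multiplicity $k+1$, and so
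the singularity is $A_{2k+1}=A_p$.
\end{proof}

\section{The Bertini--Sard theorem in characteristic $p$}
\label{E}
\noindent
Let $K$ be any field of characteristic $p$, and let $X\subset\PP^N_K$ be regular
of pure dimension $n$. We define its \textit{virtual Betti numbers}
\[
\beta_m:=(-1)^m\Big(c_m(X_m)-2\sum_{i<m}(-1)^i\,b_i(X)\Big)\qquad(m=0,\dots,n).
\]
The number $\beta_n$ does not depend on the embedding. If $X$ is smooth, then
$\beta_m=b_m(X_m)$ by Proposition~\ref{A1}. If $X$ is a complete intersection,
then $\beta_m$ is the middle Betti number of a smooth $m$-dimensional complete
intersection of the same multidegree. For a geometrically integral curve we have
$\beta_1=2g$.

\begin{thm}
\label{E1}
Suppose that $X$ is not smooth, and let $m$ be the codimension of its non-smooth
locus. Then
\[
\beta_m-b_m(X_m)=\sum\mu(x),
\]
where the sum is taken over the geometric singular points of $X_m$, and each term
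is a positive multiple of $p-1$. In particular,
\[
p\le\beta_m+1,\qquad\text{and even}\;\; p\le\beta_m\;\;\text{if $m$ is even.}
\]
Consequently, a dominant projective morphism of smooth irreducible varieties has
smooth general fibres, provided that $p>\beta_m+1$ for all the virtual Betti
numbers of its generic fibre.
\end{thm}
\begin{proof}
By Proposition~\ref{A1} the scheme $X_m$ is regular, its non-smooth locus is
finite and non-empty, and
\[
\beta_m-b_m(X_m)=(-1)^m\big(c_m(X_m)-e(X_m)\big).
\]
So the formula follows from \eqref{mil}. We pass to the separable closure of the
ground field. If $m\ge1$, then the assertion on the terms is Theorem~\ref{D1}(a).
If $m=0$, then each singular point is the spectrum of a purely inseparable
extension, and $\mu(x)=p^a-1$ for some $a\ge1$. Finally, if $m$ is even, then a
power of the hyperplane class shows that $b_m(X_m)\ge1$.
\end{proof}

The theorem also bounds the number of singular points of $X_m$ by
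$\beta_m/(p-1)$. Together with Theorem~\ref{D2} it describes all exceptions in
the upper half of the range: if $p$ is odd, $m\ge1$ and $2(p-1)>\beta_m$, then
$X_m$ has exactly one geometric singular point, and this point is of type
$A_{p-1}$.

For surfaces we insert Noether's formula $c_2=12\chi(\O_X)-K_X^2$, which holds
for local complete intersections by \cite[Corollary~18.3.1]{F}.

\begin{cor}
\label{E2}
A regular projective surface that is geometrically connected and geometrically
normal is smooth if
\[
p>12\,\chi(\O_X)-K_X^2+2\,b_1(X)-2 .
\]
\end{cor}

If $\chi(\O_X)=1$ and $b_1(X)=0$, the condition reads $p>10-K_X^2$. This agrees
with the bound $p\ge11$ of \cite{BT} for del Pezzo surfaces.

\medskip
\noindent
\textbf{Remark.}
When the singularities are not isolated, the linear sections cannot be avoided.
Let $p$ be odd, and let $C$ be the regular projective curve $y^2=z^p-t$ over
$k(t)$. Take the product of $C$ with an elliptic curve, and divide it by the
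involution that is hyperelliptic on $C$ and a translation of order two on the
elliptic curve. The quotient is a regular non-smooth surface with $c_2=0$ and
$b_1=2$. Thus $\beta_2=2$, however large $p$ is.

\medskip
The bound of Theorem~\ref{E1} is sharp in every dimension, in the following
sense.

\begin{thm}
\label{E3}
Let $n\ge1$. A regular non-smooth complete intersection of two quadrics in
$\PP^{n+2}$ exists over some field of characteristic $p$ if and only if
$p\le n+3$. These are exactly the primes allowed by Theorem~\ref{E1}.
\end{thm}
\begin{proof}
Here $\beta_m=m+1$ for odd $m$, and $\beta_m=m+4$ for even $m$. In the second
case $m+4$ is not a prime. So Theorem~\ref{E1} allows exactly the primes
$p\le n+3$.

Let $p\le n+3$ be odd, and let $a_1,\dots,a_{n+3-p}$ be distinct elements of an
algebraically closed field $k$ of characteristic $p$. We define $X$ over $k(t)$
by the two forms
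\[
q_1=\sum_{i+j=p-1}v_iv_j+\sum_i w_i^2\,,\qquad
q_2=\sum_{i+j=p-2}v_iv_j+t\,v_{p-1}^2+\sum_i a_iw_i^2
\]
in the variables $v_0,\dots,v_{p-1},w_1,\dots,w_{n+3-p}$. As $q_1$ is
non-degenerate, at a non-smooth point we have $dq_2=\lambda\,dq_1$ for some
$\lambda$, that is,
\[
v_{i-1}=\lambda v_i\quad(0<i<p),\qquad t\,v_{p-1}=\lambda v_0\,,\qquad
(a_i-\lambda)\,w_i=0 .
\]
If $v=0$, then only one $w_i$ is non-zero, and so $q_1\ne0$. If $v\ne0$, then
$\lambda^p=t$, $w=0$ and $v=(\lambda^{p-1}:\dots:\lambda:1)$, and this point does
lie on $X$. Thus $X$ has exactly one non-smooth point. In the chart $v_{p-1}=1$
the equation $q_2=0$ expresses $t$ as a function on the smooth quadric $q_1=0$.
So in this chart $X$ is the generic fibre of a function on a smooth variety, and
hence $X$ is regular.

For $p=2$ we take $\sum s_iz_i^2=\sum t_iz_i^2=0$ with indeterminate
coefficients. This scheme is nowhere smooth. It is regular, because it is a
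localization of a vector bundle over $\PP^{n+2}_k$.
\end{proof}

We close with an application to smooth varieties over an algebraically closed
field. A variety $V\subset\PP^N$ is \textit{reflexive} if it has the same
conormal variety as its dual $V^\vee$.

\begin{cor}
\label{E4}
Let $V\subset\PP^N$ be a smooth irreducible projective variety of dimension
$n+1$ whose dual is a hypersurface, and let $H$ be a smooth hyperplane section.
If
\[
p>b_n(H)-b_n(V)+1\,,
\]
then $V$ is reflexive.
\end{cor}
\begin{proof}
Let $X$ be the hyperplane section of $V$ that corresponds to the generic point of
$V^\vee$. The conormal variety of $V$ is irreducible and generically finite over
$V^\vee$. So its generic point $x$ is the only non-smooth point of $X$.

The scheme $X$ is a localization of the divisor $\sum a_iz_i=0$ in the product of
$V$ with the smooth locus of $V^\vee$. At $x$ the derivatives of this equation
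along $V$ vanish. The derivatives along $V^\vee$ vanish if and only if $x$ lies
on the conormal variety of $V^\vee$, that is, if and only if $V$ is reflexive.

Hence, if $V$ is not reflexive, then $X$ is regular but not smooth. The weak
Lefschetz theorem for $V$ gives $\beta_n=b_n(H)$ and $b_n(X)\ge b_n(V)$. By
Theorem~\ref{E1} we conclude that $p-1\le b_n(H)-b_n(V)$.
\end{proof}

\end{document}
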